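\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ii}{\mathbf i}
\newcommand{\bX}{\mathbf X}
\newcommand{\bD}{\mathbf D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\title[Normal forms for confined bosons]{Normal forms for confined bosons
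and the lifetime of the mean-field approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ confined bosons, in any dimension, with Hamiltonian
$$H=\sum_i h_i+\frac{\lambda}{N}\sum_{i<j}w(x_i-x_j),$$
where $h$ has a nonresonant discrete spectrum and $w$ is smooth. We construct
a Birkhoff normal form of arbitrary order in $\lambda$, with estimates uniform
in $N$. It implies that the occupation numbers of every regular state are
frozen up to times $\lambda^{-r}$, for any $r$.

If $\lambda\le N^{-\delta}$ for some $\delta>0$, the depletion of every regular
condensate is at most $C(1+\lambda|t|)^2/N$ for all $t$. The Hartree equation is
thus valid for $\lambda|t|\ll\sqrt N$, instead of $\lambda|t|\ll\log N$. This
time scale is optimal: for $\lambda|t|$ of order $\sqrt N$ we obtain an explicit
Gaussian dephasing law.
\end{abstract}

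\maketitle

\section{Introduction and main results}

This article determines how long the Hartree equation describes a weakly
coupled Bose gas in a nonresonant trap. The $N$-body dynamics is
\begin{equation}\label{H}
\Psi_t=e^{-itH}\Psi,\qquad
H=\sum_{i=1}^N h_i+\frac\lambda N\sum_{i<j}W_{ij},\qquad 0<\lambda\le1 .
\end{equation}
The one-particle space $\hh$ is $L^2(\R^d)$ or $L^2(\T^d)$, with
$\T=\R/2\pi\Z$, and $\Psi$ is a \emph{state}, that is, a symmetric unit vector
of $\hh^{\otimes N}$. The operator $W$ is multiplication by $w(x-y)$, where $w$
is real, even, and bounded together with all its derivatives. No sign condition
is imposed. The corresponding Hartree equation is
\begin{equation}\label{hartree}
i\partial_t\varphi_t=h\varphi_t+\lambda\,(w*|\varphi_t|^2)\varphi_t,
\qquad \varphi_0=\varphi,\quad \|\varphi\|=1 .
\end{equation}
Our results hold for every $h$ satisfying the hypotheses of
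Section~\ref{model}. We verify these hypotheses for three families.
\begin{itemize}
\item[(A)] \emph{A ring threaded by a magnetic flux:}
$h=(-i\partial_x+\theta)^2+V$ on $\T$, where $V$ is any smooth, real,
nonconstant potential. The parameter is $\theta\in\R$.
\item[(B)] \emph{A harmonic trap with a Hermite multiplier}, as in
\cite{GIP09}: $h=-\Delta+|x|^2+\Xi$ on $\R^d$. Here $\Xi$ multiplies the Hermite
function of index $p\in\Z_{\ge0}^d$ by $(1+|p|)^{-\kappa_0}\xi_p$, and
$\kappa_0\ge0$ is fixed. The parameters $\xi_p$ are independent and uniform in
$[0,1]$.
\item[(C)] \emph{Pseudo-relativistic particles:}
$h=(|-i\nabla+\theta|^2+\mu)^{1/2}$ on $\T^d$. The parameter is
$(\theta,\mu)\in\R^d\times(0,\infty)$.
\end{itemize}
Adding a constant to $h$ only changes phases, so we assume $h\ge1$.

Let $(\phi_j)_{j\ge1}$ be an orthonormal eigenbasis of $h$ and let
$n_j=\sum_i(|\phi_j\ra\la\phi_j|)_i$ be the occupation numbers. We write
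$\gamma_\Psi$ for the one-particle density matrix of $\Psi$, normalized to have
trace one, and $\|\cdot\|_{\rm tr}$ for the trace norm. The \emph{depletion} of
$\Psi$ relative to a unit vector $\psi\in\hh$ is
$$\alpha(\Psi,\psi)=1-\la\psi,\gamma_\Psi\psi\ra .$$
We also need the real numbers
\begin{equation}\label{b}
b_{jl}=\la\phi_j\otimes\phi_l,W\,\phi_j\otimes\phi_l\ra
+\mathbf 1_{j\ne l}\,\la\phi_j\otimes\phi_l,W\,\phi_l\otimes\phi_j\ra
\end{equation}
and, with $c_l=\la\phi_l,\varphi\ra$, the variances
\begin{equation}\label{sigma}
\sigma_{jk}^2=\sum_l|c_l|^2(b_{jl}-b_{kl})^2
-\Big(\sum_l|c_l|^2(b_{jl}-b_{kl})\Big)^2 .
\end{equation}

\begin{theorem}\label{main}
In each of the cases {\rm(A), (B), (C)}, the following holds for almost every
value of the parameter. For every integer $r\ge1$ there is an integer $s$, and
for every $E$ there is a constant $C$, such that the estimates below hold for
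all $N\ge1$, all $\lambda\in(0,1]$ and all $|t|\le\lambda^{-r}$.
\begin{itemize}
\item[(i)] For every state $\Psi$ with $\|h_1^s\Psi\|\le E$,
$$\frac1N\sum_j\big|\la\Psi_t,n_j\Psi_t\ra-\la\Psi,n_j\Psi\ra\big|
\le C\lambda^{1/2}.$$
\item[(ii)] If $\Psi=\varphi^{\otimes N}$ with $\|h^s\varphi\|\le E$, then
$$\alpha(\Psi_t,\varphi_t)\le C\,\frac{(1+\lambda|t|)^2}{N}+C\lambda^r .$$
\item[(iii)] For the same data, put $\tau=\lambda|t|/\sqrt N$ and define a
density matrix $\Gamma_t$ by
$$\la\phi_j,\Gamma_t\phi_k\ra
=e^{-\tau^2\sigma_{jk}^2/2}\,\la\phi_j,\varphi_t\ra\la\varphi_t,\phi_k\ra .$$
Then
$\|\gamma_{\Psi_t}-\Gamma_t\|_{\rm tr}\le C(1+\tau)^3(\lambda^{1/2}+N^{-1/2})$.
\end{itemize}
\end{theorem}

No relation between $\lambda$ and $N$ is assumed in this theorem. When $\lambda$
decays like a power of $N$, however small, the restriction on time disappears.

\begin{corollary}\label{cor}
Let $h$ be as in Theorem~\ref{main} and let $\delta>0$. There is $s$ such that,
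for $\varphi$ in the domain of $h^s$, $\Psi=\varphi^{\otimes N}$ and
$0<\lambda\le N^{-\delta}$,
\begin{equation}\label{global}
\alpha(\Psi_t,\varphi_t)\le C\,\frac{(1+\lambda|t|)^2}{N}
\qquad\text{for all }t\in\R,
\end{equation}
with $C$ independent of $N$, $\lambda$ and $t$. Moreover, for fixed $\tau>0$ and
$t=\tau\sqrt N/\lambda$,
\begin{equation}\label{purity}
\lim_{N\to\infty}\Tr\gamma_{\Psi_t}^2
=\sum_{j,k}|c_j|^2|c_k|^2e^{-\tau^2\sigma_{jk}^2}.
\end{equation}
\end{corollary}

The limit \eqref{purity} is smaller than $1$ as soon as two occupied modes
satisfy $b_{jj}+b_{kk}\ne2b_{jk}$. In case (C), for instance, this means that
the Fourier coefficient of $w$ at the difference of their momenta is not zero.
Complete condensation is then lost at times of order $\sqrt N/\lambda$, and no
equation for a single wave function can describe the gas on that scale.

Let us compare with earlier work. The derivation of \eqref{hartree} goes back to
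Hepp \cite{Hep74} and Spohn \cite{Spo80}; singular potentials and rates of
convergence are treated in \cite{EY01,RS09,KP10,Pic11,CLS11}. The resulting
bounds have the form $Ce^{C\lambda|t|}/N$, and so stop at
$\lambda|t|\sim\log N$. This barrier has been passed in two situations. On
$\R^3$, when the Hartree solution disperses, the bounds can be made
subexponential or uniform in time \cite{Lee18,DL22,NRS25}. For a confined gas,
Benedikter, Boccato and Morellini \cite{BBM26} recently obtained, at fixed
coupling, a norm approximation whose error grows linearly in time. Their data
consist of a few excitations over the constant condensate on the torus, and
their argument rests on the stationarity of that condensate. We know of no
earlier result of this kind for general condensates in a trap, which neither
disperse nor are stationary. Statement (iii) is a rigorous form of the phase
diffusion predicted in \cite{LY96,WWG96}. Statement (i) needs no condensation at
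all, and excludes thermalization on every time scale polynomial in $1/\lambda$.

In the time variable $\lambda t$, \eqref{H} is the usual mean-field dynamics,
with an interaction of order one and the stiff trap $h/\lambda$. To reach the
time $t=\lambda^{-r}$, the exponential bounds require
$N\gg\exp(C\lambda^{1-r})$ particles, whereas (ii) requires
$N\gg\lambda^{2-2r}$. Our results have two limitations. They do not reach the
time $\sqrt N$ at a coupling independent of $N$. Also, in dimension $d\ge2$ we
do not verify the nonresonance condition for $-\Delta+V$ with a multiplicative
potential $V$.

\medskip

The proof is based on a Birkhoff normal form. For nonlinear PDEs this method was
developed in \cite{Bam03,BG06}, and for the harmonic oscillator in \cite{GIP09}.
Applying it to \eqref{hartree} would not suffice, since the link between
\eqref{hartree} and \eqref{H} is the very thing that is missing at long times.
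We therefore put $H$ itself in normal form. The interaction has norm of order
$\lambda N$, so the expansion is carried out on few-body kernels. This is in the
spirit of the prethermalization theorems for lattice systems \cite{ADHH17},
where the expansion is carried out on local terms.

The main difficulty comes from the modes of energy larger than
$L=\lambda^{-\eta}$, with $\eta$ small, for which the small divisors are out of
control. As in the work on Klein--Gordon equations \cite{BFG20,BBGI25}, we keep
the terms that exchange one high mode for another. More precisely, we conjugate
$H$ to
$$\bD+\Op(K)+R,$$
where $\bD$ is a function of the occupation numbers, $R$ has high order in
$\lambda$, and every term of $\Op(K)$ both annihilates and creates a particle in
a high mode. The operator $\Op(K)$ is not negligible and does not conserve the
number $\cN$ of such particles. However, the terms that change $\cN$ involve at
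least three high modes. In a classical problem this would close a bootstrap
argument. Here $\cN/N$ is an operator of norm one, and we close the estimate
instead on the saturated observable $\min(\cN/(\rho N),1)$, with
$\rho=\lambda^{2r}$. This works for all $N$, including $\rho N<1$. Finally, under
$\bD$ the fluctuations of the occupation numbers are constant, and they shift
the frequencies by $O(\lambda/\sqrt N)$. This accounts for both (ii) and (iii).

Section~\ref{birk} contains the normal form theorem. In Section~\ref{dyn} we
deduce (i)--(iii) in an abstract setting, and then check the hypotheses, first
on the ring and then in arbitrary dimension.

\section{The many-body normal form}\label{birk}

\subsection{The abstract setting}\label{model}
Let $\hh$ be a separable Hilbert space. Let $h\ge1$ be self-adjoint, with an
orthonormal eigenbasis $(\phi_j)_{j\ge1}$ and eigenvalues
$\omega_1\le\omega_2\le\cdots$ such that
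\begin{equation}\label{weyl}
\#\{j:\omega_j\le L\}\le CL^{C},\qquad L\ge1 .
\end{equation}
For $I=(j_1,\dots,j_k)\in\N^k$ put
$\phi_I=\phi_{j_1}\otimes\dots\otimes\phi_{j_k}$ and
$\omega_I=\omega_{j_1}+\dots+\omega_{j_k}$. We write $I\sim J$ if $J$ is a
permutation of $I$.

\begin{definition}\label{NR}
The operator $h$ is \emph{nonresonant} if for every $k\ge1$ there are
$c,\kappa>0$ such that
$$|\omega_I-\omega_J|\ge c\,(\omega_I+\omega_J)^{-\kappa}
\qquad\text{for all } I,J\in\N^k \text{ with } I\not\sim J .$$
\end{definition}

For an integer $s\ge1$ and a bounded operator $B$ on $\hh^{\otimes k}$, set
$$\Lambda_k=(h_1^{2s}+\dots+h_k^{2s})^{1/2},\qquad
\|B\|_s=\max\big(\|B\|,\|\Lambda_kB\Lambda_k^{-1}\|\big).$$
This norm is submultiplicative and invariant under permutations of the
variables. It equals $\|B\|$ when $B$ is diagonal in the basis $(\phi_I)$. Since
$\Lambda_{k+1}^2=\Lambda_k^2+h_{k+1}^{2s}$, we also have
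$\|B\otimes1\|_s\le\|B\|_s$.

Our hypotheses are the following: $h$ satisfies \eqref{weyl} and is nonresonant,
and $W$ is a self-adjoint operator on $\hh^{\otimes2}$ that commutes with the
exchange of the two variables and satisfies
\begin{equation}\label{W}
\|W\|_s<\infty\qquad\text{for every }s .
\end{equation}
We define $H$ by \eqref{H} and put $H_0=\sum_ih_i$.

All operators are defined on the full tensor product $\hh^{\otimes N}$. An
\emph{observable} is a bounded operator on this space that commutes with
permutations. If $\ii=(i_1,\dots,i_k)$ is a tuple of distinct particles, $B_\ii$
denotes $B$ acting on these particles; sums over $\ii$ always run over such
tuples. Constants may depend on $h$, $W$, $r$, $s$, $E$ and on the degrees
introduced below, but never on $N$, $\lambda$, $L$ or $t$.

\subsection{Polynomials and Lipschitz observables}
The following calculus is a variant of the one in \cite{FKS09}.

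\begin{definition}
A \emph{polynomial} of degree at most $\ell$ is a family $A=(A_{k,m})$, indexed
by $k\ge1$ and $m\ge0$ with $k+m\le\ell$, where $A_{k,m}$ is a bounded operator
on $\hh^{\otimes k}$ independent of $N$. We set
$$\Op(A)=\sum_{k,m}N^{1-k-m}\sum_\ii(A_{k,m})_\ii,\qquad
\|A\|=\sum_{k,m}\|A_{k,m}\|,$$
and we define $\|A\|_s$ in the same way. We call $A$ self-adjoint, or skew, if
all its components are self-adjoint, or skew-adjoint.
\end{definition}

Regarding $W$ as a component of type $(2,0)$, we have $H=H_0+\lambda\Op(W/2)$.

\begin{proposition}\label{bra}
{\rm(i)} If $A$ and $B$ have degrees at most $\ell$ and $\ell'$, there is a
polynomial $\ad_AB$ of degree at most $\ell+\ell'-1$, bilinear in $(A,B)$, with
$$[\Op(A),\Op(B)]=\Op(\ad_AB),\qquad\|\ad_AB\|_s\le C\|A\|_s\|B\|_s .$$
It is self-adjoint if $A$ is skew and $B$ is self-adjoint.

{\rm(ii)} If $X$ is skew, then
$\|h_1^se^{\Op(X)}\Psi\|\le e^{C\|X\|_s}\|h_1^s\Psi\|$ for every state $\Psi$.
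\end{proposition}

\begin{proof}
(i) Consider components of types $(k,m)$ and $(k',m')$. The commutator
$[A_\ii,B_{\ii'}]$ vanishes unless the two tuples share $a\ge1$ particles. Sort
the pairs $(\ii,\ii')$ according to which entries coincide. Each of the finitely
many patterns gives a sum over tuples of $k+k'-a$ distinct particles, with the
prefactor $N^{2-k-m-k'-m'}$. This is a component of type
$(k+k'-a,\,m+m'+a-1)$. It is the commutator of copies of $A$ and $B$ acting on
some of the variables, and the assertions follow.

(ii) The operator $\Op(X)$ is bounded on the domain of $\Lambda_N$, so
$\Phi=e^{u\Op(X)}\Psi$ is a $C^1$ function of $u$ with values in that domain.
For a component $X$ of type $(k,m)$, the operator $X_\ii$ is skew-adjoint and
commutes with $h_i$ for $i\notin\ii$. Hence
$$|\mathrm{Re}\la\Lambda_N\Phi,\Lambda_NX_\ii\Phi\ra|
=|\mathrm{Re}\la(\Lambda_k)_\ii\Phi,(\Lambda_k)_\ii X_\ii\Phi\ra|
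\le k\|X\|_s\|h_1^s\Phi\|^2 .$$
There are at most $N^k$ tuples, and $\|\Lambda_N\Phi\|^2=N\|h_1^s\Phi\|^2$.
Gronwall's lemma gives the result.
\end{proof}

The norm of $\Op(A)$ is in general of order $N$. To obtain bounds uniform in $N$
we use the quantum Lipschitz constant of \cite{DMTL21}, rescaled as follows.

\begin{definition}
For an observable $F$, let $\Lip F=N\inf\|F-G\|$, where the infimum is over the
bounded operators $G$ that act trivially on the first particle.
\end{definition}

\begin{proposition}\label{lip}
Let $F$ be an observable.
\begin{itemize}
\item[(i)] For every $k$-tuple $\ii$ there is an operator $F^\ii$, acting
trivially on the particles of $\ii$, with $\|F-F^\ii\|\le2k\Lip F/N$.
Consequently $\|[\Op(A),F]\|\le C\|A\|\Lip F$.
\item[(ii)] If $X$ is skew, $|u|\le1$ and $F_u=e^{u\Op(X)}Fe^{-u\Op(X)}$, then
$$\|F_u-F\|\le C\|X\|\Lip F,\qquad \Lip F_u\le e^{C\|X\|}\Lip F .$$
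\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\mathsf E_i$ replace an operator by its partial expectation in the
vector $\phi_1$ of particle $i$, tensored with the identity of that particle.
The maps $\mathsf E_i$ are commuting contractions, and $\mathsf E_i$ fixes the
operators that act trivially on particle $i$. Thus
$\|F-\mathsf E_iF\|\le2\Lip F/N$, and
$F^\ii=\mathsf E_{i_1}\cdots\mathsf E_{i_k}F$ has the required property. Since
$[A_\ii,F]=[A_\ii,F-F^\ii]$, the bound on the commutator follows.

(ii) The first bound follows from (i). Write $\Op(X)=\bX'+\bX''$, where $\bX''$
collects the tuples that contain particle $1$. There are at most $kN^{k-1}$ such
$k$-tuples, so $\|[\bX'',F_u]\|\le C\|X\|\Lip F_u/N$. By Duhamel's formula,
$$F_u=e^{u\bX'}Fe^{-u\bX'}+\int_0^ue^{(u-v)\bX'}[\bX'',F_v]e^{-(u-v)\bX'}\,dv .$$
Conjugation by $e^{u\bX'}$ is an isometry that preserves the operators acting
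trivially on particle $1$. Therefore
$\Lip F_u\le\Lip F+C\|X\|\,\big|\int_0^u\Lip F_v\,dv\big|$, and Gronwall's lemma
applies.
\end{proof}

\subsection{The normal form theorem}
Given $L\ge1$, let $P$ be the spectral projection of $h$ onto $[1,L]$ and let
$M$ be its rank. The modes $j\le M$ are called \emph{low} and the others
\emph{high}. A polynomial $K$ is \emph{exterior} if
$$K_{k,m}=(1-P^{\otimes k})K_{k,m}(1-P^{\otimes k})\qquad\text{for all }k,m .$$
For an ordinary real polynomial $z(x,\varepsilon)$ in $x\in\R^M$ and
$\varepsilon\in\R$, let $|z|$ be the sum of the moduli of its coefficients, and
put
$$\widehat z=N\,z(n_1/N,\dots,n_M/N,1/N).$$
We first solve the homological equation.

\begin{lemma}\label{homo}
Let $B$ be a self-adjoint polynomial of degree at most $\ell$. There are a skew
polynomial $X$, self-adjoint polynomials $Y$ and $K$ with $K$ exterior, and a
real polynomial $z$, all of degree at most $\ell$, such that
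$$[\Op(X),H_0]=\Op(Y),\qquad \Op(Y+B)=\widehat z+\Op(K),$$
the second identity holding on symmetric vectors. Moreover
$$\|X\|_s+\|Y\|_s+\|K\|_s+|z|\le CL^{a}\|B\|_s,$$
where the exponent $a$ depends on $\ell$ and $h$ but not on $s$.
\end{lemma}

\begin{proof}
It suffices to treat one component, of type $(k,m)$, with entries
$B_{IJ}=\la\phi_I,B\phi_J\ra$. Call $I$ low if all its entries are low. Let
$K=(1-P^{\otimes k})B(1-P^{\otimes k})$, and let $B^{\rm res}$ retain only the
entries with $I\sim J$ and $J$ low. Put
$$Y=K+B^{\rm res}-B,\qquad
X_{IJ}=\frac{Y_{IJ}}{\omega_J-\omega_I}\ \ (I\not\sim J),\qquad
X_{IJ}=0\ \ (I\sim J).$$
If $Y_{IJ}\ne0$, then $I\not\sim J$ and one of the two indices, say $J$, is low.
In that case $|\omega_I-\omega_J|\ge cL^{-\kappa}$. This follows from
Definition~\ref{NR} if $\omega_I\le2kL$, and from $\omega_J\le kL$ otherwise.

Split $X$ into its low columns and the remaining parts of its low rows. This
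writes $X$ as a sum of at most $2M^k$ operators $D_1BD_2$, where $D_1$ and $D_2$
are diagonal and $\|D_1\|\|D_2\|\le CL^\kappa$. Hence
$\|X\|_s\le CM^kL^\kappa\|B\|_s$. In the same way
$\|B^{\rm res}\|_s\le M^k\|B\|_s$, and clearly $\|K\|_s\le\|B\|_s$. The identity
$[X,h_1+\dots+h_k]=Y$ holds entrywise, with $X$ and $Y$ bounded. So $\Op(X)$
preserves the domain of $H_0$, and $[\Op(X),H_0]=\Op(Y)$.

Suppose that $I\sim J$ and that each mode $j$ occurs $\mu_j$ times in $I$. On
symmetric vectors,
$$\sum_\ii(|\phi_I\ra\la\phi_J|)_\ii=\sum_\ii(|\phi_I\ra\la\phi_I|)_\ii
=\prod_jn_j(n_j-1)\cdots(n_j-\mu_j+1).$$
Therefore $\Op(B^{\rm res})=\widehat z$ with $|z|\le CM^k\|B\|$, and $z$ is real
because $B$ is self-adjoint. We conclude with \eqref{weyl}.
\end{proof}

For $B=W/2$ this construction gives, in the notation \eqref{b},
\begin{equation}\label{z1}
z_1(x,\varepsilon)=\frac12\sum_{j,l\le M}b_{jl}x_jx_l
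-\frac\varepsilon2\sum_{j\le M}b_{jj}x_j,\qquad |b_{jl}|\le2\|W\| .
\end{equation}

\begin{theorem}\label{thm:nf}
For every integer $\nu\ge1$ there is $\eta>0$ with the following property. Let
$0<\lambda\le1$ and $L=\lambda^{-\eta}$. There are a skew polynomial $X$, an
exterior self-adjoint polynomial $K$ and a real polynomial $z$, independent of
$N$ and of degree at most $\nu+1$, such that on symmetric vectors
$$e^{\Op(X)}He^{-\Op(X)}=\bD+\Op(K)+R,\qquad\bD=H_0+\widehat z .$$
For every $s$ there is a constant $C$ such that
\begin{itemize}
\item[(a)] $\|X\|_s+\|K\|_s\le C\lambda^{1/2}$ and $M\le C\lambda^{-1/2}$;
\item[(b)] $|z-\lambda z_1|\le C\lambda^{3/2}$;
\item[(c)] $R$ is an observable, and $\|[R,F]\|\le C\lambda^\nu\Lip F$ for every
observable $F$.
\end{itemize}
\end{theorem}

\begin{proof}
Keep $L$ free for the moment. We look for $X=\sum_{p=1}^\nu\lambda^pX_p$ and
$Y=\sum_{p=1}^\nu\lambda^pY_p$ with $[\Op(X_p),H_0]=\Op(Y_p)$. With
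$\bX=\Op(X)$, Taylor's formula reads
\begin{align*}
e^{\bX}He^{-\bX}={}&H_0+\sum_{q=0}^{\nu-1}\frac1{q!}
\Op\Big(\ad_X^q\Big(\frac{\lambda W}2+\frac Y{q+1}\Big)\Big)\\
&+\int_0^1\frac{(1-u)^{\nu-1}}{(\nu-1)!}\,e^{u\bX}
\Op\Big(\ad_X^\nu\Big(\frac{\lambda W}2+\frac{1-u}\nu\,Y\Big)\Big)e^{-u\bX}\,du .
\end{align*}
For $p\le\nu$, the coefficient of $\lambda^p$ in the sum is $\Op(Y_p+B_p)$. Here
$B_1=W/2$, and $B_p$ is a self-adjoint polynomial of degree at most $p+1$, built
from $W$ and from $X_{p'}$, $Y_{p'}$ with $p'<p$. Applying Lemma~\ref{homo} to
$B_p$ defines $X_p$, $Y_p$, $K_p$, $z_p$ by induction. We put
$K=\sum\lambda^pK_p$ and $z=\sum\lambda^pz_p$.

The remainder $R$ is the integral together with the terms of the sum of order
larger than $\nu$. It is a combination, with bounded total weight, of operators
$\lambda^pe^{u\bX}\Op(A)e^{-u\bX}$, where $p\ge\nu+1$, $0\le u\le1$, and $A$
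belongs to a finite list of iterated brackets of $W$, $X_{p'}$ and $Y_{p'}$.

By Proposition~\ref{bra}(i), Lemma~\ref{homo} and \eqref{weyl}, there is $a>0$,
depending on $\nu$ but not on $s$, such that $M$, the numbers $|z_p|$, and the
norms $\|\cdot\|_s$ of $X_p$, $K_p$ and these brackets are all at most $CL^a$.
Take $\eta=1/(2a)$, so that $L^a=\lambda^{-1/2}$. This gives (a) and (b), and
(c) follows from Proposition~\ref{lip}.
\end{proof}

\section{Consequences for the dynamics}\label{dyn}

\subsection{General nonresonant traps}
For a polynomial $A$ and $\psi\in\hh$, define a one-particle operator $A^\psi$
as follows. In $A_{k,0}$, take the expectation in $\psi$ with respect to all
variables but one, then sum over the $k$ choices of the remaining variable and
over $k$. In the abstract setting the Hartree equation is
$i\partial_t\varphi_t=(h+\lambda(W/2)^{\varphi_t})\varphi_t$. For a pair
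potential this is \eqref{hartree}.

\begin{theorem}\label{thm:abs}
Under the hypotheses of Section~\ref{model}, the conclusions of
Theorem~\ref{main} and Corollary~\ref{cor} hold.
\end{theorem}

The proof occupies this subsection. Given $r$, we apply Theorem~\ref{thm:nf}
with $\nu=9r$, and then fix an integer $s\ge\nu/(2\eta)$. We assume
$\|h_1^s\Psi\|\le E$ and $|t|\le\lambda^{-r}$, and we set
$$\Phi_t=e^{\Op(X)}\Psi_t,\qquad\Theta_t=e^{-it\bD}\Phi_0 .$$

\subsubsection{Control of the high modes}

\begin{proposition}\label{high}
For every observable $F$,
$$\big|\la\Phi_t,[\Op(K)+R,F]\Phi_t\ra\big|\le C\lambda^{3r}\Lip F .$$
\end{proposition}

\begin{proof}
Let $\cN=\sum_i(1-P)_i$, and set
$$\rho=\lambda^{2r},\qquad f(x)=\min\Big(\frac{x}{\rho N},1\Big),\qquad
y(t)=\la\Phi_t,f(\cN)\Phi_t\ra .$$
We claim that every state $\Phi$ satisfies
\begin{equation}\label{key}
\big|\la\Phi,[\Op(K),f(\cN)]\Phi\ra\big|\le C\rho^{1/2}\la\Phi,f(\cN)\Phi\ra .
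\end{equation}
Consider a component $K$ acting on the particles $1,\dots,k$. Let $\pi_a$ be the
projection onto the configurations in which exactly $a$ of these particles are
in high modes, and let $\cN'=\sum_{i>k}(1-P)_i$. Since $K$ is exterior,
$$[K,f(\cN)]=\sum_{\substack{1\le a,a'\le k\\ a\ne a'}}
\pi_aK\pi_{a'}\big(f(\cN'+a')-f(\cN'+a)\big).$$
In each term $a+a'\ge3$. The last factor is bounded by $k/(\rho N)$. As
$a,a'\ge1$, it vanishes outside the range of $\chi=\mathbf 1(\cN'+1<\rho N)$,
and $\chi$ commutes with $K$ and with the $\pi_a$.

On the range of $\chi$ we have $\cN\le k(\cN'+1)\le k\rho N$, and the inequality
$\cN\le k\rho N$ implies $\cN/N\le k\rho f(\cN)$. In the state $\Phi$ the
variables $(1-P)_i$ are exchangeable. Given $\cN$, the probability that $a$
prescribed particles are in high modes is therefore at most $(\cN/N)^a$. Since
$0\le f\le1$, we obtain for $a\ge1$
$$\|\pi_a\chi\Phi\|^2\le
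C\big\la\Phi,\mathbf 1(\cN\le k\rho N)(\cN/N)^a\Phi\big\ra
\le C\rho^a\la\Phi,f(\cN)\Phi\ra .$$
It follows that
$$|\la\Phi,[K,f(\cN)]\Phi\ra|\le\frac{C\|K\|}{\rho N}\,\rho^{3/2}
\la\Phi,f(\cN)\Phi\ra .$$
Summing over the tuples with the weight $N^{1-k-m}$ proves \eqref{key}.

The observable $f(\cN)$ commutes with $\bD$, and $\Lip f(\cN)\le1/\rho$. By
\eqref{key} and Theorem~\ref{thm:nf}(c),
$$|y'|\le C\lambda^ry+C\lambda^{\nu-2r}.$$
Proposition~\ref{bra}(ii) gives
$y(0)\le\rho^{-1}L^{-2s}\|h_1^s\Phi_0\|^2\le C\lambda^{\nu-2r}$. Using
$\cN/N\le f(\cN)$ and Gronwall's lemma, we get for $|t|\le\lambda^{-r}$
$$\|(1-P)_1\Phi_t\|^2\le y(t)\le C\lambda^{\nu-3r}=C\lambda^{6r}.$$
Hence $\|K_\ii\Phi_t\|\le C\lambda^{3r}$ for every component of $K$. By
Proposition~\ref{lip}(i),
$$|\la\Phi_t,[K_\ii,F]\Phi_t\ra|\le2\|K_\ii\Phi_t\|\,\|F-F^\ii\|
\le C\lambda^{3r}\Lip F/N .$$
We sum over $\ii$ and use Theorem~\ref{thm:nf}(c) once more.
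\end{proof}

\subsubsection{The diagonal dynamics and the occupation numbers}
For a finitely supported sequence $\mathsf n$ of nonnegative integers, put
$D(\mathsf n)=\sum_j\omega_j\mathsf n_j+Nz(\mathsf n/N,1/N)$, so that
$\bD=D(n)$. Let $e_j$ be the $j$-th unit sequence. We define three kinds of
diagonal operators on $\hh$ by
\begin{gather*}
\Delta(\mathsf n)\phi_j=\big(D(\mathsf n+e_j)-D(\mathsf n)\big)\phi_j,\\
\Omega(x)\phi_j=\big(\omega_j+\partial_{x_j}z(x,0)\big)\phi_j,\qquad
\beta_l\phi_j=\mathbf 1_{j,l\le M}\,b_{jl}\phi_j,
\end{gather*}
where $\partial_{x_j}z=0$ for $j>M$. If $\sum_j\mathsf n_j\le N-1$ and
$x\in[0,1]^M$, then
\begin{equation}\label{freq}
\Big\|\Delta(\mathsf n)-\Omega(x)
-\lambda\sum_{l\le M}\Big(\frac{\mathsf n_l}N-x_l\Big)\beta_l\Big\|
\le C\lambda^{3/2}\Big(\frac1N+\Big|\frac{\mathsf n}N-x\Big|\Big),
\end{equation}
where $|\cdot|$ is the Euclidean norm of the first $M$ coordinates. Indeed, by
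\eqref{z1} the contribution of $\lambda z_1$ to the left side is exactly zero,
and that of $z-\lambda z_1$ is bounded by Theorem~\ref{thm:nf}(b). Taking
$x=\mathsf n/N$, we deduce
\begin{equation}\label{incr}
\|\Delta(\mathsf n+e_l)-\Delta(\mathsf n)\|\le C\lambda/N
\qquad\text{if }\textstyle\sum_j\mathsf n_j\le N-2 .
\end{equation}

Let $n^{(i)}$ denote the occupation numbers of the particles other than $i$, and
let $\Delta^{(i)}$ be $\Delta(n^{(i)})$ acting on particle $i$. Then
\begin{equation}\label{split}
\bD=D(n^{(i)})+\Delta^{(i)} .
\end{equation}
The two terms commute, and the first acts trivially on particle $i$.

Let $F=N^{-1}\sum_iB_i$ with $\|B\|\le1$. By \eqref{split},
$$F(u):=e^{iu\bD}Fe^{-iu\bD}
=\frac1N\sum_ie^{iu\Delta^{(i)}}B_ie^{-iu\Delta^{(i)}}.$$
Drop the term $i=1$, and remove particle $1$ from $n^{(i)}$ in the other terms.
The result acts trivially on particle $1$, so \eqref{incr} gives
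$\Lip F(u)\le C(1+\lambda|u|)$. Moreover
$$\frac d{du}\la\Phi_u,F(t-u)\Phi_u\ra=i\la\Phi_u,[\Op(K)+R,F(t-u)]\Phi_u\ra .$$
We integrate from $0$ to $t$, apply Proposition~\ref{high}, and take the
supremum over $B$. This gives the first of the two bounds
\begin{equation}\label{compare}
\|\gamma_{\Phi_t}-\gamma_{\Theta_t}\|_{\rm tr}\le C\lambda^r,\qquad
\|\gamma_{\Psi_t}-\gamma_{\Phi_t}\|_{\rm tr}\le C\lambda^{1/2}.
\end{equation}
The second follows from Proposition~\ref{lip}(ii). Since $\bD$ commutes with
every $n_j$, the diagonal of $\gamma_{\Theta_t}$ does not depend on $t$. Thus
\eqref{compare} proves statement (i).

\subsubsection{The mean-field approximation}
For a unit vector $\psi$, let $p^\psi=|\psi\ra\la\psi|$ and $q^\psi=1-p^\psi$,
so that $\alpha(\Phi,\psi)=\|q_1^\psi\Phi\|^2$. The next two statements are
short-time estimates of a standard type. We prove them in the form that we need,
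using Pickl's counting method \cite{Pic11,KP10} for the depletion.

\begin{lemma}\label{lln}
Let $B$ be bounded on $\hh^{\otimes k}$, and let $\bar B$ be its expectation in
$\psi$ with respect to the last $k-1$ variables. For every state $\Phi$,
$$\Big\|\Big(N^{1-k}\sum_{\ii:\,i_1=1}B_\ii-\bar B_1\Big)\Phi\Big\|
\le C\|B\|\Big(\alpha(\Phi,\psi)+\frac1N\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Write $p$, $q$, $\alpha$ for $p^\psi$, $q^\psi$, $\alpha(\Phi,\psi)$. The sum
has $N^{k-1}(1+O(1/N))$ terms. Taking the expectations one variable at a time,
we write $B-\bar B\otimes1$ as a sum of $k-1$ operators $G$, each satisfying
$\|G\|\le2\|B\|$ and $pGp=0$ in one of the last $k-1$ variables. Fix the other
particles of the tuple, and let $G_{(i)}$ denote $G$ with particle $i$ in that
variable. It suffices to bound $N^{-1}\sum_iG_{(i)}\Phi$, where $i$ runs over the
remaining particles.

We have $G_{(i)}=G_{(i)}q_i+q_iG_{(i)}p_i$, and the first part contributes at
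most $\|G\|\alpha^{1/2}$. For $i\ne i'$, the projection $q_{i'}$ commutes with
$G_{(i)}$, so
$$|\la q_iG_{(i)}p_i\Phi,q_{i'}G_{(i')}p_{i'}\Phi\ra|
=|\la q_iG_{(i)}p_iq_{i'}\Phi,q_{i'}G_{(i')}p_{i'}q_i\Phi\ra|
\le\|G\|^2\alpha .$$
Hence the second part contributes at most $\|G\|(\alpha+1/N)^{1/2}$.
\end{proof}

Let $A$ be a self-adjoint polynomial and let $h'$ be either $h$ or $0$. The
equation $i\partial_u\psi_u=(h'+A^{\psi_u})\psi_u$ has a bounded polynomial
nonlinearity and conserves the norm. It therefore defines a global flow on the
unit sphere.

\begin{proposition}\label{mf}
{\rm(i)} If $\Phi$ is a state and
$\Phi(u)=\exp\big(-iu(\sum_ih'_i+\Op(A))\big)\Phi$, then
$$\alpha(\Phi(u),\psi_u)+1/N\le e^{C\|A\||u|}\big(\alpha(\Phi,\psi_0)+1/N\big).$$
{\rm(ii)} If $h'=0$, then
$\|e^{-i\Op(A)}\psi_0^{\otimes N}-e^{i\vartheta}\psi_1^{\otimes N}\|\le C\|A\|$
for some $\vartheta\in\R$.
\end{proposition}

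\begin{proof}
(i) Let $\mathbf A$ be the part of $\Op(A)$ that involves particle $1$.
Differentiating in the interaction picture, we find
$$\partial_u\alpha(\Phi(u),\psi_u)
=i\big\la\Phi(u),[\mathbf A-A_1^{\psi_u},q_1^{\psi_u}]\Phi(u)\big\ra .$$
The components with $m\ge1$ contribute $O(\|A\|/N)$ to $\mathbf A$. By
Lemma~\ref{lln}, the right side is at most $C\|A\|(\alpha+1/N)$ in modulus.

(ii) By Duhamel's formula, it suffices to show that
$(\Op(A)-\sum_iA_i^\psi)\psi^{\otimes N}$ is a real multiple of
$\psi^{\otimes N}$, up to an error of norm $C\|A\|$. For a component with
$m\ge1$ we have $\|\Op(A)\|\le\|A\|$. For a component of type $(k,0)$, write
$A\psi^{\otimes k}=\sum_Sv_S$, where $S\subset\{1,\dots,k\}$ is the set of
variables in which $v_S$ is orthogonal to $\psi$; in the other variables $v_S$
is proportional to $\psi$. The contribution of $v_S$ to
$\Op(A)\psi^{\otimes N}$ is a sum of at most $N^{|S|}$ mutually orthogonal
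vectors, each of norm at most $CN^{1-|S|}\|A\|$. Its norm is thus at most
$CN^{1-|S|/2}\|A\|$, which is sufficient for $|S|\ge2$. The sets with $|S|=1$
give $(1+O(1/N))\sum_i(q^\psi A^\psi)_i\psi^{\otimes N}$. The empty set and
$\sum_i(p^\psi A^\psi)_i\psi^{\otimes N}$ give real multiples of
$\psi^{\otimes N}$.
\end{proof}

We now prove statement (ii). Let $\Psi=\varphi^{\otimes N}$, and let $S_u$ be
the flow of $\partial_u\psi=X^\psi\psi$, which corresponds to $A=iX$ and $h'=0$.
Set
$$\psi=S_1\varphi,\quad x_l=|\la\phi_l,\psi\ra|^2,\quad\Omega=\Omega(x),\quad
\psi_t=e^{-it\Omega}\psi,\quad\tilde\varphi_t=S_{-1}\psi_t .$$
None of these objects depends on $N$. Proposition~\ref{mf}(i) gives
$\alpha(\Phi_0,\psi)\le C/N$. Apply Lemma~\ref{lln} to
$\sum_l\beta_l\otimes|\phi_l\ra\la\phi_l|$, whose norm is at most $2\|W\|$, and
to each $1\otimes|\phi_l\ra\la\phi_l|$ with $l\le M$. Together with
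\eqref{freq}, this yields
$$\|(\Delta^{(1)}-\Omega\otimes1)\Phi_0\|
\le C(\lambda+\lambda^{3/2}M^{1/2})N^{-1/2}\le C\lambda N^{-1/2}.$$
The operators $\Delta^{(1)}$ and $\Omega\otimes1$ commute. By \eqref{split},
\begin{align*}
\alpha(\Theta_t,\psi_t)^{1/2}&=\|q_1^{\psi_t}e^{-it\Delta^{(1)}}\Phi_0\|\\
&\le\|q_1^\psi\Phi_0\|+|t|\,\|(\Delta^{(1)}-\Omega\otimes1)\Phi_0\|
\le C\,\frac{1+\lambda|t|}{\sqrt N}.
\end{align*}
We pass from $\Theta_t$ to $\Phi_t$ by \eqref{compare}, and from $\Phi_t$ to
$\Psi_t$ by Proposition~\ref{mf}(i). The result is
\begin{equation}\label{tilde}
\alpha(\Psi_t,\tilde\varphi_t)\le C(1+\lambda|t|)^2/N+C\lambda^r .
\end{equation}

It remains to compare $\tilde\varphi_t$ with the Hartree solution. Fix $\lambda$
and $t$, and let $N\to\infty$. Proposition~\ref{mf}(i), with $h'=h$ and
$A=\lambda W/2$, shows that $\gamma_{\Psi_t}\to p^{\varphi_t}$. Hence
\eqref{tilde} gives
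\begin{equation}\label{class}
\|p^{\varphi_t}-p^{\tilde\varphi_t}\|^2
=1-|\la\varphi_t,\tilde\varphi_t\ra|^2\le C\lambda^r .
\end{equation}
This inequality does not involve $N$. Combined with \eqref{tilde}, it proves
(ii) for every $N$.

\subsubsection{Dephasing}
We prove statement (iii). Error terms are measured in trace norm. Put
$\epsilon=\lambda t/N$, so that $N\epsilon^2=\tau^2$. We may assume
$|\epsilon|\le1$, since otherwise $\tau\ge\sqrt N$ and the estimate is trivial.

Let $l_2,\dots,l_N$ be independent random indices with law $(x_l)_{l\ge1}$, and
put $\mathsf n=\sum_ie_{l_i}$. By \eqref{split}, the one-particle density matrix
of $e^{-it\bD}\psi^{\otimes N}$ is
$\EE\,e^{-it\Delta(\mathsf n)}p^\psi e^{it\Delta(\mathsf n)}$. By
\eqref{compare} and Proposition~\ref{mf}(ii), it differs from $\gamma_{\Psi_t}$
by $O(\lambda^{1/2})$.

The diagonal operators $\zeta_i=\beta_{l_i}-\EE\beta_{l_i}$ are independent,
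centered, and bounded by $4\|W\|$. Since $\EE|\mathsf n/N-x|^2\le2/N$, estimate
\eqref{freq} gives
$$|t|\;\EE\Big\|\Delta(\mathsf n)-\Omega-\frac\lambda N\sum_i\zeta_i\Big\|
\le C\tau(\lambda^{1/2}+N^{-1/2}).$$
All these operators commute. Let $\zeta$ have the common law of the $\zeta_i$,
and define, for trace class $\varrho$,
$$\mathcal T\varrho=\EE\,e^{-i\epsilon\zeta}\varrho\,e^{i\epsilon\zeta},\qquad
\cL'\varrho=\EE\,[\zeta,[\zeta,\varrho]] .$$
We have shown that
$$\gamma_{\Psi_t}=\mathcal T^{N-1}p^{\psi_t}
+O\big((1+\tau)(\lambda^{1/2}+N^{-1/2})\big).$$
The map $\mathcal T$ is a positive, trace preserving contraction, and
$\mathcal T=1-\epsilon^2\cL'/2+O(|\epsilon|^3)$. For $u\ge0$, the map
$e^{-u\cL'}$ is a limit of powers of maps of this form, so it has the same three
properties. A telescoping sum gives
$$\|\mathcal T^{N-1}-e^{-\tau^2\cL'/2}\|\le C(N|\epsilon|^3+\epsilon^2)
\le C(1+\tau)^3N^{-1/2}.$$

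Define $\cL$ like $\cL'$, but with the law $(|c_l|^2)$ and without the cutoff
$\mathbf 1_{j,l\le M}$ in $\beta_l$. It multiplies the $(j,k)$ entry by
$\sigma_{jk}^2$. Hence $\Gamma_t=e^{-\tau^2\cL/2}p^{\varphi_t}$, which is a
density matrix.

The maps $S_{\pm1}$ move unit vectors by $O(\|X\|)=O(\lambda^{1/2})$, and
$\|(1-P)\varphi\|\le EL^{-s}\le E\lambda^{1/2}$. With \eqref{class}, this gives
$$\|p^{\psi_t}-p^{\varphi_t}\|_{\rm tr}+\|(1-P)\psi_t\|
+\sum_l\big|\mathbf 1_{l\le M}x_l-|c_l|^2\big|\le C\lambda^{1/2}.$$
We may therefore replace both $p^{\psi_t}$ and $p^{\varphi_t}$ by
$Pp^{\psi_t}P$. The space of operators $P\varrho P$ is invariant under $\cL$ and
$\cL'$. On this space the two maps differ only through the weights $|c_l|^2$ and
$\mathbf 1_{l\le M}x_l$, so $\|\cL-\cL'\|\le C\lambda^{1/2}$ there. The
corresponding semigroups at time $\tau^2/2$ differ by $O(\tau^2\lambda^{1/2})$.
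This proves (iii).

\subsubsection{Proof of Corollary~\ref{cor}}
Take $r\ge1+1/\delta$. Then $\lambda^r\le1/N$ and $\lambda^{-r}\ge N/\lambda$.
For $|t|\le\lambda^{-r}$, \eqref{global} follows from (ii). For larger $|t|$ it
is trivial, because $\alpha\le1$. The time $t=\tau\sqrt N/\lambda$ is covered by
(i) and (iii) once $N\ge\tau^2$. Together they show that
$\Tr\gamma_{\Psi_t}^2-\Tr\Gamma_t^2\to0$ and that the diagonal
$(|\la\phi_j,\varphi_t\ra|^2)_j$ of $\Gamma_t$ tends to $(|c_j|^2)_j$ in
$\ell^1$. This gives \eqref{purity} and completes the proof of
Theorem~\ref{thm:abs}. \qed

\subsection{Bosons on a ring}\label{ring}
To prove Theorem~\ref{main}, it remains to check the hypotheses of
Section~\ref{model}. In all three families the eigenvalues can be labelled by
lattice points $p$; we call them $E_p$. They grow at least like $|p|$, so
\eqref{weyl} holds. For a finitely supported integer sequence $a\ne0$, put
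$$F_a=\sum_pa_pE_p,\qquad J_a=1+\max\{|p|:a_p\ne0\}.$$
Suppose that, on a given set of parameters, there are for every $\ell$ constants
$C,c>0$ with
\begin{equation}\label{meas}
\mathrm{meas}\{|F_a|\le\varepsilon\}\le CJ_a^C\varepsilon^c
\qquad\text{for }\varepsilon>0\text{ and }0<\textstyle\sum_p|a_p|\le\ell .
\end{equation}
The number of such $a$ with $J_a\le J$ is polynomial in $J$. By the
Borel--Cantelli lemma, $h$ is then nonresonant for almost every parameter in
that set.

In case (A) the domain of $\Lambda_2$ is $H^{2s}(\T^2)$, so \eqref{W} holds.

\begin{proposition}\label{resA}
Let $V\in C^\infty(\T,\R)$ be nonconstant. Then
$h_\theta=(-i\partial_x+\theta)^2+V$ is nonresonant for almost every $\theta$.
\end{proposition}

As for the mass parameter in \cite{Bam03}, we bound from below some derivative
of $F_a$ with respect to the parameter. Here the eigenvalues are not explicit,
and we use complex values of $\theta$ to treat the low ones.

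\begin{proof}
Constants cancel in $\omega_I-\omega_J$, so we may assume that the mean
$\la V\ra$ of $V$ is zero. The spectrum is even and $1$-periodic in $\theta$. It
therefore suffices to prove \eqref{meas} on
$\mathcal I=[2\delta_0,\frac12-2\delta_0]$, for every small $\delta_0>0$. Let
$$\Sigma=\{\theta\in\mathbb C:\ \delta_0<\mathrm{Re}\,\theta<\tfrac12-\delta_0\}.$$

\emph{Step 1: the eigenvalues.} For real $\theta\in\Sigma$ they are simple.
Indeed, if $u$ is an eigenfunction, then $e^{i\theta x}u$ and its conjugate
solve the same second order equation with different Floquet multipliers.

Let $\theta\in\Sigma$, $j\in\Z$ and $k=j+\theta$. For every integer $n\ne0$,
$$|(k+n)^2-k^2|=|n|\,|2k+n|\ge\delta_0|k|,$$
because $|2k+n|\ge|k|$ if $|n|\le|k|$, and $|2k+n|\ge2\delta_0$ in all cases.
The operator $h_\theta$ is a bounded perturbation of a normal operator. By
analytic perturbation theory \cite[Chapter VII]{Kat}, for $|k|\ge k_0$ it has
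exactly one eigenvalue $\cE(k)$ within distance $\|V\|_\infty$ of $k^2$. This
eigenvalue is simple and holomorphic, and its spectral projection is within
$O(1/|k|)$ of the unperturbed one. Fix $j_0\ge k_0+1$ and put
$E_j(\theta)=\cE(j+\theta)$ for $|j|\ge j_0$. The other $2j_0-1$ eigenvalues are
the roots of a monic polynomial with coefficients holomorphic in $\Sigma$. For
real $\theta$ we label them $E_j(\theta)$, $|j|<j_0$, as analytic functions. For
$\mathrm{Im}\,\theta>k_0$ they are the numbers $\cE(j+\theta)$, $|j|<j_0$.

For every $m$, we claim that
\begin{equation}\label{asym}
\cE(k)=k^2+\sum_{i=2}^m\mathsf c_ik^{-i}+O(|k|^{-m-1}),\qquad
\mathsf c_2=\tfrac14\la V^2\ra>0 .
\end{equation}
Put $D_x=-i\partial_x$ and $u_0=1$. Define $\mathsf c_n=\la Vu_n\ra$ and
functions $u_{n+1}$ of mean zero by
$$2D_xu_{n+1}=-(D_x^2+V)u_n+\sum_{n'=0}^n\mathsf c_{n'}u_{n-n'} .$$
Then $e^{ijx}\sum_{n\le m+1}k^{-n}u_n$ solves the eigenvalue equation for
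$k^2+\sum_{n\le m}\mathsf c_nk^{-n}$ up to $O(|k|^{-m-1})$. Applying the
spectral projection gives the expansion. With $g=D_x^{-1}V$, one finds
$u_1=-g/2$ and $u_2=V/4+(g^2-\la g^2\ra)/8$. Hence
$\mathsf c_0=\mathsf c_1=0$ and $\mathsf c_2=\la V^2\ra/4$. By Cauchy's
estimates, \eqref{asym} can be differentiated when
$\mathrm{Re}\,\theta\in\mathcal I$. In particular $E_j^{(i)}=O(|j|^{-5})$ on
$\mathcal I$ as $|j|\to\infty$, for each $i\ge3$.

\emph{Step 2: $F_a'''$ does not vanish identically.} Suppose that it does.
Continue this relation analytically in $\Sigma$ up to
$\mathrm{Im}\,\theta>k_0$, along a path that avoids the isolated zeros of the
discriminant of the polynomial of Step 1. Distinct roots stay distinct. We
obtain $\sum_ja'_j\cE'''(j+\theta)=0$, where $a'$ is a rearrangement of $a$. Let
$n\ge0$ be the least integer with $\sum_ja'_jj^n\ne0$. By \eqref{asym}, as
$\mathrm{Im}\,\theta\to\infty$ with $\mathrm{Re}\,\theta\in\mathcal I$,
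$$\sum_ja'_j\cE'''(j+\theta)\sim
-24\,\mathsf c_2\binom{-5}{n}\Big(\sum_ja'_jj^n\Big)\theta^{-5-n},$$
which is a contradiction.

\emph{Step 3: relations between large indices.} Assume $\sum_j|a_j|\le\ell$, and
put $j_*=\min\{|j|:a_j\ne0\}$ and $\kappa=\ell^2+4\ell$. We show that there is
$j_1$, depending on $\ell$, such that for $j_*\ge j_1$
\begin{equation}\label{large}
\max_{3\le i\le\ell+2}|F_a^{(i)}(\theta)|\ge c\,j_*^{-\kappa^\ell},
\qquad\theta\in\mathcal I .
\end{equation}
By the pigeonhole principle there is $Q=j_*^{\kappa^n}$, with $0\le n\le\ell-1$,
such that no index in the support of $a$ satisfies $Q<|j|\le Q^\kappa$. Let
$\mathcal J$ be the set of indices in the support with $|j|\le Q$, and put
$y_j=1/(j+\theta)$. For $i\ge3$, \eqref{asym} with $m=\kappa^\ell+1$ gives
$$F_a^{(i)}(\theta)=\sum_{j\in\mathcal J}a_jy_j^{i+2}g_i(y_j)
+O(Q^{-5\kappa})+O(j_*^{-\kappa^\ell-1}),$$
where $g_i$ is a polynomial with $g_i(0)\ne0$.

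Consider the determinant of the matrix $(y_j^{i+2}g_i(y_j))$, with
$3\le i\le|\mathcal J|+2$ and $j\in\mathcal J$. It is an alternating polynomial
in the $y_j$, divisible by $\prod_jy_j^5$. Computing its homogeneous part of
lowest degree, we see that it equals
$$\pm\prod_jy_j^5\,\prod_{j<j'}(y_j-y_{j'})\,
\Big(\prod_ig_i(0)+O(1/j_*)\Big).$$
Since $|y_j|\ge c/Q$ and $|y_j-y_{j'}|\ge c/Q^2$, its modulus is at least
$cQ^{-\kappa}$ for large $j_*$. The entries are bounded and the $a_j$ are
nonzero integers. By Cramer's rule, one of the sums over $\mathcal J$ has
modulus at least $cQ^{-\kappa}\ge cj_*^{-\kappa^\ell}$. For large $j_*$ it
dominates both error terms, and \eqref{large} follows.

\emph{Step 4: the other relations.} There are $n_0$ and $c>0$ such that
$\max_{3\le i\le n_0}|F_a^{(i)}|\ge c$ on $\mathcal I$ whenever
$\sum_j|a_j|\le\ell$ and $j_*<j_1$. Otherwise there would be such sequences
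$a^{(n)}$, and points $\theta_n\in\mathcal I$, with
$|F_{a^{(n)}}^{(i)}(\theta_n)|\le1/n$ for $3\le i\le n$. Along a subsequence,
$\theta_n\to\theta$ and $a^{(n)}$ converges pointwise to some $a$, which is not
zero because $j_*<j_1$. The support of $a^{(n)}-a$ escapes to infinity, so its
contribution to each derivative of order at least $3$ tends to zero. Then
$F_a'''$ vanishes to infinite order at $\theta$, contrary to Step 2.

\emph{Step 5: conclusion.} Increasing $n_0$ if necessary, we have on
$\mathcal I$
$$\max_{3\le i\le n_0}|F_a^{(i)}|\ge\varsigma:=cJ_a^{-\kappa^\ell},\qquad
\|F_a\|_{C^{n_0+1}}\le CJ_a^2 .$$
Cut $\mathcal I$ into $O(J_a^2/\varsigma)$ intervals on each of which one of
these derivatives has modulus at least $\varsigma/2$. On an interval where
$|F_a^{(i)}|\ge\varsigma/2$, the classical sublevel set estimate bounds the
measure of $\{|F_a|\le\varepsilon\}$ by $C(\varepsilon/\varsigma)^{1/i}$. This
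proves \eqref{meas}.
\end{proof}

\subsection{Traps in arbitrary dimension}
In case (B), $h$ and $-\Delta+|x|^2$ are diagonal in the same basis and have
comparable eigenvalues. The domain of $\Lambda_2$ is therefore that of the
$s$-th power of the harmonic oscillator on $\R^{2d}$. It consists of the
functions $u$ such that $x^{\mathsf a}\partial^{\mathsf b}u\in L^2$ for
$|\mathsf a|+|\mathsf b|\le2s$. In case (C), the domain of $\Lambda_2$ is
$H^s(\T^{2d})$. Multiplication by $w(x-y)$ is bounded on both spaces, which
gives \eqref{W}.

\begin{proposition}\label{resBC}
In cases {\rm(B)} and {\rm(C)}, $h$ is nonresonant for almost every value of the
parameter.
\end{proposition}

\begin{proof}
In case (B), choose $p$ with $a_p\ne0$. Then $F_a$ is an affine function of
$\xi_p$ whose slope has modulus at least $J_a^{-\kappa_0}$. Fubini's theorem
gives \eqref{meas}.

In case (C), $E_p=(|p+\theta|^2+\mu)^{1/2}$. Restrict $(\theta,\mu)$ to a
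compact box, let $p_1,\dots,p_n$ be the support of $a$, and set
$$G_a=\prod_{\epsilon\in\{\pm1\}^n}\ \sum_{i=1}^n\epsilon_ia_{p_i}E_{p_i}.$$
This expression is even in each $E_{p_i}$. It is thus a polynomial in
$(\theta,\mu)$ with integer coefficients, of degree at most $2^\ell$. It is not
zero: if $\theta$ is such that the numbers $|p_i+\theta|$ are distinct, the
functions $\mu\mapsto E_{p_i}$ have distinct branch points and are linearly
independent. By equivalence of norms, the supremum of $|G_a|$ on the box is
bounded below independently of $a$.

The Remez inequality in several variables \cite{BrG73} states that a polynomial
$G\ne0$ of degree at most $m$ on a box satisfies
$\mathrm{meas}\{|G|\le\varepsilon\sup|G|\}\le C\varepsilon^{1/m}$. Each factor
of $G_a$ is $O(J_a)$, so $|F_a|\le\varepsilon$ implies
$|G_a|\le CJ_a^{2^\ell}\varepsilon$. This proves \eqref{meas}.
\end{proof}

Theorem~\ref{main} and Corollary~\ref{cor} now follow from
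Theorem~\ref{thm:abs} and Propositions~\ref{resA} and~\ref{resBC}.

\end{document}
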